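\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{intro_theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{intro_definition}{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbf{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\G}{\mathbf{G}(n,m)}
\newcommand{\Hm}{\mathscr{H}^m}
\newcommand{\Test}{\mathscr{D}}
\newcommand{\h}{\mathbf{h}_F}
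\newcommand{\n}{\mathbf{n}_F}
\newcommand{\dF}{\delta_F}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\without}{\sim}
\newcommand{\restrict}{\mathop{\llcorner}}

\title{Perpendicularity and Locality of Anisotropic Mean Curvature at Arbitrary Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For integrands given by a uniformly convex norm of class $3$, we prove that the anisotropic mean curvature of an integral varifold of codimension one is perpendicular to the varifold and local. The multiplicity is arbitrary, and the first variation need only be a Radon measure. This solves a problem of Kolasi\'nski and Santilli. More generally, if the density is real and bounded from below, then it is approximately differentiable, and both properties hold after a term given by its logarithmic gradient is subtracted. For the area integrand this is proved in every codimension. The lower bound on the density cannot be omitted.
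\end{abstract}

\section*{Introduction}

\textbf{General hypothesis.}
Throughout the introduction, $m<n$ are positive integers, $U \subset \R^n$ is open, and $F \colon \G \to \R$ is of one of two types:
\begin{itemize}
\item $m=n-1$ and $F(T)=\phi(u)$ for a unit normal $u$ of $T$, where $\phi$ is a uniformly convex norm of class $3$ away from $0$;
\item $m$ is arbitrary and $F=1$.
\end{itemize}
The proofs cover every integrand which is admissible in the sense of \ref{def:admissible}. If the first variation $\dF V$ of a varifold $V$ with respect to $F$ is representable by integration, we write its absolutely continuous part as $-\h(V,\cdot)\|V\|$.

\textbf{Motivation.}
The vector $\h(V,\cdot)$ is defined by duality, so it is not evident that it behaves like a mean curvature. One would like it to be \emph{perpendicular} to $V$. One would also like it to be \emph{local}, that is, to agree for two varifolds almost everywhere on their intersection. For $F=1$ and integral varifolds, perpendicularity is due to Brakke \cite[5.8]{Bra78} and is basic to his mean curvature flow. Locality was proved in special cases in \cite{AM03,Sch04,Sch09,LM09} and in general by Menne \cite[4.8]{Men13}.

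The general results of Brakke and Menne rely on the monotonicity identity and on approximation by functions with an integer number of values. The first tool is lost for anisotropic $F$ and the second for real densities. In the anisotropic case, the closest result is that of Kolasi\'nski and Santilli \cite{KS26}. They obtain both properties in codimension one, for bounded mean curvature, on the set where the density equals $1$, and they state perpendicularity at points of higher density as an open problem. For real densities and $F=1$, Santilli \cite{San21} proved second order rectifiability when the mean curvature is bounded. We know of no description of the mean curvature vector for general real densities, even if $F=1$.

\textbf{Description of results.}
Our first result solves the problem of \cite{KS26}, and requires no bound on the mean curvature.

\begin{intro_theorem}[see Corollary \ref{cor:integral}]
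Suppose $V_1,V_2 \in \mathbf{IV}_m(U)$ and $\|\dF V_1\|$, $\|\dF V_2\|$ are Radon measures. Then, $\h(V_1,x)$ is perpendicular to $\Tan^m(\|V_1\|,x)$ for $\|V_1\|$ almost all $x$, and $\h(V_1,x)=\h(V_2,x)$ for $\Hm$ almost all $x$ at which both varifolds have positive density.
\end{intro_theorem}

It is a special case of a theorem on the following class.

\begin{intro_definition}[see Definition \ref{def:density}]
A varifold $V \in \mathbf{RV}_m(U)$ satisfies the \emph{density hypothesis} if $\|\dF V\|$ is a Radon measure and $\boldsymbol{\Theta}^m(\|V\|,x) \geq 1$ for $\|V\|$ almost all $x$.
\end{intro_definition}

Below, $B(T)$ is the stress tensor of $F$, see \ref{def:integrand}. For $F=1$ it is the orthogonal projection onto $T$.

\begin{intro_theorem}[see Theorems \ref{thm:density} and \ref{thm:locality}]
Suppose $V$ satisfies the density hypothesis and $\theta = \boldsymbol{\Theta}^m(\|V\|,\cdot)$. Then, for $\|V\|$ almost all $x$, the function $\theta$ has an approximate gradient $\nabla\theta(x)$ in $T=\Tan^m(\|V\|,x)$, and
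\[
 \n(V,x) = \h(V,x) - B(T)\big(\nabla\theta(x)/\theta(x)\big)
\]
is perpendicular to $T$. If $V_1$ and $V_2$ satisfy the density hypothesis, then $\n(V_1,x)=\n(V_2,x)$ for $\Hm$ almost all $x$ at which both have positive density.
\end{intro_theorem}

Thus, for $F=1$, the tangential part of the mean curvature is $\nabla\log\theta$ and the normal part is local. Both assertions may fail if the density is not bounded from below, see \ref{ex:tree}.

Our use of the isoperimetric inequality resembles the observation behind Chou's decomposition theorem \cite[4.9, 4.11]{Cho22}: if the density is at least $1$, then a nonzero piece of a varifold cannot be light unless its first variation is large. This uses the gap between $0$ and $1$ in the range of the density, but not integrality. We consider a different splitting. Near almost every point, we split $V$ into one sheet of class $1$ and a light remainder. The gap forces the remainder to have a small projection onto the tangent plane (see \ref{lem:sheet}) and to contribute little to the height of $V$ (see \ref{lem:apriori}). Consequently, two measures obtained by projecting $V$ record the density and the height of the sheet at most points. These measures solve linear elliptic systems up to small errors, and all results are read off from those systems.

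The one recent result on which we rely is the anisotropic isoperimetric inequality of Firester and Tsiamis \cite{FT26}, stated in \ref{ex:admissible}. It is not needed for $F=1$.

\textbf{Organization of this paper.}
Section \ref{sec:notation} fixes the notation. Section \ref{sec:integrands} describes the integrands, and Section \ref{sec:elliptic} contains a lemma on linear systems. Section \ref{sec:estimates} derives three estimates from the first variation. In Section \ref{sec:sheet}, we split off a sheet and prove decay of height and tilt. The main theorems are proved in Section \ref{sec:main}.

\section{Notation}\label{sec:notation}

\paragraph{Symbols and conventions.}
We follow \cite{Fed69} and \cite{All72}. In particular, $A \without B$ is the difference of sets, $\bullet$ denotes inner products, $\mathbf{U}(a,r)$ and $\B(a,r)$ are open and closed balls, and $\Test$ denotes spaces of test functions. We abbreviate $\B_\rho=\B(0,\rho)$. The orthogonal projection onto a plane $T$ is $T_\natural$, and $J(L)$ is the Jacobian of a linear map $L$ defined on an $m$ plane. We put $\|\zeta\|_k=\sum_{j \leq k}\sup|D^j\zeta|$. A distribution $R$ representable by integration is identified with a vector-valued measure, whose variation is $\|R\|$.

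Whenever a plane $S \in \G$ has been chosen, we let $\Omega_\rho=S\cap\mathbf{U}(0,\rho)$ and $\Omega=\Omega_1$. The \emph{derivative} of a measure on $\Omega$ is the Radon--Nikodym derivative of its absolutely continuous part with respect to $\Hm$. For a distribution $R$ on $\Omega$ and $0<\rho\leq 1$, we define
\[
 [R]_\rho=\sup\{R(\zeta) : \text{$\zeta$ is a test function on $\Omega_\rho$ and $|D\zeta|\leq 1$}\}.
\]
For functions $\psi_r$ on $\Omega$, the phrase ``$\psi_r=o(r)$ in measure'' means that $\psi_r/r \to 0$ in $\Hm$ measure as $r \to 0+$. Unless stated otherwise, $\Gamma$ denotes positive finite numbers which depend only on $n$ and $F$ and may change from line to line.

\section{Integrands}\label{sec:integrands}

In this section, we isolate the two properties of $F$ that will be used.

\begin{definition}\label{def:integrand}
An \emph{integrand} is a positive function $F$ of class $3$ on $\G$. For $T\in\G$, we define $B(T)\in\Hom(\R^n,\R^n)$ by
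\[
 B(T)\bullet L=\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}F\big((\mathbf 1+tL)[T]\big)\,J\big((\mathbf 1+tL)|T\big)
 \quad\text{for $L\in\Hom(\R^n,\R^n)$},
\]
and we put $p_T=F(T)^{-1}B(T)^*$, $q_T=\mathbf 1-p_T$, and $T'=\im q_T$. The first variation of $V\in\mathbf{V}_m(U)$ is
\[
 \dF V(g)=\textstyle\int B(T)\bullet Dg(x)\ud V(x,T)\quad\text{for $g\in\Test(U,\R^n)$}.
\]
\end{definition}

\begin{remark}
The number $B(T)\bullet L=F(T)\trace(p_T L)$ depends only on $L|T$, and it equals $F(T)\trace(L|T)$ if $L[T]\subset T$. Hence $p_T$ is a projection onto $T$, in general not orthogonal, and $\R^n=T\oplus T'$. The map $T\mapsto p_T$ is of class $2$.
\end{remark}

\begin{definition}\label{def:admissible}
An integrand $F$ is \emph{admissible} if there exists $0<\gamma<\infty$ with the following two properties.
\begin{enumerate}
\item\label{it:usac} $|T_\natural-S_\natural|^2\leq\gamma\trace(p_Tq_S)$ whenever $S,T\in\G$.
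\item\label{it:iso} $\|V\|(\R^n)^{1-1/m}\leq\gamma\|\dF V\|(\R^n)$ whenever $V\in\mathbf{RV}_m(\R^n)$ is nonzero, has compact support, and has density at least $1$ almost everywhere.
\end{enumerate}
\end{definition}

Condition \eqref{it:usac} is the uniform scalar atomic condition of De Rosa and Tione \cite{DT22}.

\begin{example}\label{ex:admissible}
The integrand $F=1$ is admissible. Indeed, $\trace(p_Tq_S)=\frac12|T_\natural-S_\natural|^2$, and \eqref{it:iso} follows from \cite[7.1]{All72}.

Next, let $m=n-1$ and let $F$ be given by a uniformly convex norm $\phi$ of class $3$ away from $0$. If $u$ and $v$ are unit normals of $T$ and $S$, then $q_T(x)=(u\bullet x)\nabla\phi(u)/\phi(u)$, so that
\[
 \trace(p_Tq_S)=1-\frac{u\bullet\nabla\phi(v)}{\phi(u)}\cdot\frac{v\bullet\nabla\phi(u)}{\phi(v)}.
\]
By uniform convexity, both fractions have modulus at most $1-\Gamma^{-1}\min|u\pm v|^2$. This gives \eqref{it:usac}. For $m\geq2$, condition \eqref{it:iso} holds for every integrand of codimension one given by an even convex function; this is the theorem of Firester and Tsiamis \cite{FT26}. For further results of this type, including higher codimension, see \cite{DP26,DGPR26,FT26}.

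For $m=1$ and $n=2$, condition \eqref{it:iso} is elementary. Choose $S$ such that $|T_\natural-S_\natural|\geq1$ on a set of positive $V$ measure, and write $q_S(x)=\ell(x)w$ with $|w|=1$. Test $\dF V$ with $\psi(\ell(x))w$, where $\psi$ is nondecreasing and $0\leq\psi\leq1$. By \eqref{it:usac}, the image under $\ell$ of the weight of that set is at most $\Gamma\|\dF V\|(\R^2)\mathscr L^1$. By the coarea formula and the density bound, the derivative of this image is at least $\Gamma^{-1}$ on a set of positive measure.
\end{example}

From now on, $F$ is a fixed admissible integrand. For $A\in\Hom(S,S')$, we let $\graph A=\{y+A(y):y\in S\}$ and $f_S(A)=F(\graph A)J(\mathbf 1_S+A)$.

\begin{lemma}\label{lem:expansion}
Suppose $S\in\G$, $p=p_S$, and $q=q_S$. Then, there exists a bilinear form $Q_S$ on $\Hom(S,S')$ with $|Q_S|\leq\Gamma$ and $Q_S(A,A)\geq\Gamma^{-1}|A|^2$ such that the following statements hold whenever $T\in\G$, $e=|T_\natural-S_\natural|$, $A_T=qp_T|S$, and $L\in\Hom(S,S')$.
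\begin{enumerate}
\item\label{it:exp1} $|p_T-p|+|qp_T|\leq\Gamma e$ and $|pp_Tp-p|\leq\Gamma e^2$.
\item\label{it:exp2} $|\trace(p_TLp)-Q_S(A_T,L)|\leq\Gamma e^2|L|$.
\item\label{it:exp3} $|f_S(L)-F(S)|\leq\Gamma|L|^2$ if $|L|\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $T\mapsto p_T$ is Lipschitzian, and $pq=qp=0$ implies
\[
 qp_T=q(p_T-p),\quad p-pp_Tp=p(q_T-q)^2p,\quad qp_Tq=q(p_T-p)^2q.
\]
This proves \eqref{it:exp1} and $|qp_Tq|\leq\Gamma e^2$.

The map $A\mapsto pp_{\graph A}|S'$ is of class $2$ and vanishes at $0$. Let $\Lambda$ be its differential at $0$, and define $Q_S(A,L)=\trace(\Lambda(A)L)$. It suffices to verify \eqref{it:exp2} for small $e$. In that case $T=\graph A$, where $|A|$ is comparable to $e$, and $A_T=App_T|S=A+O(e^3)$. Hence \eqref{it:exp2} follows from Taylor's formula. Moreover, the identity $qp_Tq=(qp_Tp)(pp_Tq)+(qp_Tq)^2$ gives
\[
 \trace(p_Tq)=Q_S(A,A)+O(e^3).
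\]
Letting $A$ tend to $0$ along a ray, we infer the lower bound for $Q_S$ from \ref{def:admissible}\eqref{it:usac}.

Finally, $Df_S(0)(L)=B(S)\bullet(Lp)=F(S)\trace(pLp)=0$, which yields \eqref{it:exp3}. All constants are uniform in $S$, as $\G$ is compact.
\end{proof}

\section{Elliptic systems}\label{sec:elliptic}

A measure which almost solves an elliptic system is close to a true solution, both weakly and at most points. The use of weak type estimates for such a purpose is taken from \cite{DR16,DDG18}; it is related to Allard's strong constancy lemma \cite{All86}.

\begin{lemma}\label{lem:weyl}
Suppose $S\in\G$, $Y$ is an inner product space of dimension at most $n$, $Q$ is a bilinear form on $\Hom(S,Y)$ with $|Q|\leq\kappa$ and $Q(A,A)\geq\kappa^{-1}|A|^2$, and the operator $\mathcal L$ is defined by
\[
 \textstyle\int u\bullet\mathcal L\zeta\ud\Hm=\int Q(Du,D\zeta)\ud\Hm\quad\text{for $u,\zeta\in\Test(S,Y)$}.
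\]
Suppose $R$ is a finite $Y$-valued measure on $\Omega$ with derivative $w$, $c\in Y$, $\varepsilon\geq0$, and
\[
 \big|R(\mathcal L\zeta)-\textstyle\int c\bullet\zeta\ud\Hm\big|\leq\varepsilon\|\zeta\|_2\quad\text{for $\zeta\in\Test(\Omega,Y)$}.
\]
Then, there exists a smooth $u\colon\Omega\to Y$ with $\int u\bullet\mathcal L\zeta\ud\Hm=\int c\bullet\zeta\ud\Hm$ for all such $\zeta$ and
\begin{gather*}
 [R-u]_1\leq\Gamma\varepsilon,\qquad \Hm(\Omega\cap\{|w-u|>t\})\leq\Gamma\varepsilon/t\quad\text{for $t>0$},\\
 \|u|\Omega_{1/2}\|_2\leq\Gamma([R]_1+\varepsilon+|c|),
\end{gather*}
where $\Gamma$ depends only on $n$ and $\kappa$.
\end{lemma}

\begin{proof}
We have $\|\zeta\|_2\leq\Gamma\sup|D^2\zeta|$ for $\zeta\in\Test(\Omega,Y)$. By the theorems of Hahn--Banach and Riesz, there is a tensor-valued measure $E$ on $\Omega$ of total variation at most $\Gamma\varepsilon$ such that
\[
 R(\mathcal L\zeta)-\textstyle\int c\bullet\zeta\ud\Hm=E(D^2\zeta).
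\]
The symbol of $\mathcal L$ is invertible away from $0$, so $\mathcal K=D^2\mathcal L^{-1}$ is a Fourier multiplier whose symbol is smooth away from $0$ and homogeneous of degree $0$. Such an operator is the sum of a constant matrix and a principal value convolution with a smooth homogeneous kernel of mean zero on spheres, and both it and its adjoint are of weak type $(1,1)$; see \cite[Chapters II, III]{Ste70}. The cancellation of the kernel gives $\sup|\mathcal K\psi|\leq\Gamma\sup|D\psi|$ for $\psi\in\Test(\Omega,Y)$.

Define the distribution $R'$ on $S$ by $R'(\psi)=E(\mathcal K\psi)$, and let $u=R-R'$ on $\Omega$. Then $[R']_1\leq\Gamma\varepsilon$, and $u$ solves the stated system because $\mathcal K\mathcal L\zeta=D^2\zeta$. Interior estimates for elliptic systems with constant coefficients show that $u$ is smooth and that $\|u|\Omega_{1/2}\|_2\leq\Gamma([u]_1+|c|)$.

If $\eta_s$ are standard mollifiers, then $R'*\eta_s=\mathcal K^*(E*\eta_s)$, whence
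\[
 \Hm\{|R'*\eta_s|>t\}\leq\Gamma\varepsilon/t.
\]
As $s\to0+$, the functions $R'*\eta_s$ converge to $w-u$ almost everywhere in $\Omega$. Fatou's lemma gives the remaining estimate.
\end{proof}

We write $\mathcal L_S$ for the operator associated with the form $Q_S$ of \ref{lem:expansion}.

\section{A priori estimates}\label{sec:estimates}

\begin{definition}\label{def:density}
Suppose $U\subset\R^n$ is open. We say $V\in\mathbf{RV}_m(U)$ satisfies the \emph{density hypothesis} if $\|\dF V\|$ is a Radon measure and $\boldsymbol{\Theta}^m(\|V\|,x)\geq1$ for $\|V\|$ almost all $x$. For such $V$, we let
\[
 \mu=\|V\|,\qquad\tau(x)=\Tan^m(\mu,x),\qquad\nu=(F\circ\tau)\mu.
\]
We let $\theta(x)=\boldsymbol{\Theta}^m(\mu,x)$ where this is a real number not less than $1$, and $\theta(x)=0$ elsewhere. Thus $\mu=\theta\Hm$ and $\dF V(g)=\int\trace(p_\tau Dg)\ud\nu$. The function $\h(V,\cdot)$ is defined by requiring $\dF V+\h(V,\cdot)\mu$ to be singular with respect to $\mu$.
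\end{definition}

\begin{definition}\label{def:setting}
Suppose $V$ satisfies the density hypothesis, $\B_5\subset U$, $S\in\G$, $b\in S'$, and $|b|\leq1$. With $p=p_S$ and $q=q_S$, we define the height, the tilt, and a cylinder by
\[
 z(x)=q(x)-b,\quad e(x)=|\tau(x)_\natural-S_\natural|,\quad C=\{x:|p(x)|<1,\ |z(x)|<1\}.
\]
We fix a smooth radial $\chi\colon\R^n\to[0,1]$ with support in $\mathbf U(0,1)$ and $\chi=1$ on $\B_{1/2}$, and we put
\begin{gather*}
 \Phi=p_\#\big(\chi(z)\,\nu\restrict C\big),\qquad\Psi=p_\#\big(\chi(z)z\,\nu\restrict C\big),\\
 X=\textstyle\int_C(e^2+|z|^2)\ud\mu+\int_C|z|\ud\|\dF V\|,\\
 g_\zeta(x)=\chi(z(x))\,\zeta(p(x))\quad\text{for $\zeta\in\Test(\Omega,\R^n)$}.
\end{gather*}
\end{definition}

Note that $C\subset\B_3$ and $\dist(x,S+b)\leq|z(x)|\leq\Gamma\dist(x,S+b)$. The three lemmas of this section refer to the situation of \ref{def:setting}. The first is the Caccioppoli inequality, as in \cite{All86,DT22}.

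\begin{lemma}\label{lem:caccioppoli}
There holds
\[
 \textstyle\int_{\B_4}e^2\ud\mu\leq\Gamma\int_{\B_5}|z|^2\ud\mu+\Gamma\int_{\B_5}|z|\ud\|\dF V\|.
\]
\end{lemma}

\begin{proof}
Choose a cutoff function $\eta$ with support in $\B_5$ and $\eta=1$ on $\B_4$, and let $g=\eta^2z$. Since $p(z)=0$, we have
\[
 \trace(p_\tau Dg)=\eta^2\trace(p_\tau q)+2\eta D\eta\big((p_\tau-p)z\big)\geq\gamma^{-1}\eta^2e^2-\Gamma\eta e|z|.
\]
Integrate with respect to $\nu$ and apply Young's inequality.
\end{proof}

The next lemma is the form in which we use the principle that pieces of $V$ cannot be light. The pieces are the parts of $V$ above a given height, and the slicing argument is that of \cite[7.1]{All72}.

\begin{lemma}[a priori estimate]\label{lem:apriori}
Suppose $Z$ is a Borel subset of $\B_3$. Then,
\[
 \textstyle\int_Z|z|^2\ud\mu\leq\Gamma\mu(Z)^{1/m}\Big(\int_{\B_4}(e^2+|z|^2)\ud\mu+\|\dF V\|(\B_4)\Big).
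\]
\end{lemma}

\begin{proof}
Let $k=\eta|z|^2$, where $\eta$ is a cutoff function with support in $\B_4$ and $\eta=1$ on $\B_3$. For $t>0$, define
\[
 E_t=\{k>t\},\quad V_t=V\restrict E_t\times\G,\quad s(t)=\textstyle\int_{E_t}|Dk\circ p_\tau|\ud\nu.
\]
For smooth $\psi\colon\R\to\R$ and $g\in\Test(\R^n,\R^n)$, we have
\[
 \trace\big(p_\tau D(\psi(k)g)\big)=\psi(k)\trace(p_\tau Dg)+\psi'(k)\,Dk(p_\tau g).
\]
Letting $\psi$ approximate the characteristic function of $(t,\infty)$, we obtain
\[
 \|\dF V_t\|(\R^n)\leq\|\dF V\|(E_t)-\Gamma s'(t)
\]
whenever the nonincreasing function $s$ is differentiable at $t$. If $\mu(E_t)>0$, then \ref{def:admissible}\eqref{it:iso} applies to $V_t$ and gives
\[
 \mu(Z\cap E_t)\leq\mu(Z)^{1/m}\mu(E_t)^{1-1/m}\leq\gamma\mu(Z)^{1/m}\|\dF V_t\|(\R^n).
\]
Integration in $t$ yields
\[
 \textstyle\int_Zk\ud\mu\leq\Gamma\mu(Z)^{1/m}\big(\int k\ud\|\dF V\|+\int|Dk\circ p_\tau|\ud\nu\big).
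\]
Finally, $k\leq\Gamma$ and $|Dk\circ p_\tau|\leq\Gamma(|z|^2+|z|e)$ by \ref{lem:expansion}\eqref{it:exp1}.
\end{proof}

\begin{lemma}\label{lem:projection}
The following two estimates hold.
\begin{enumerate}
\item\label{it:proj1} $|\Phi(\Div\zeta)-\dF V(g_\zeta)|\leq\Gamma X\|\zeta\|_1$ for $\zeta\in\Test(\Omega,S)$.
\item\label{it:proj2} $|\Psi(\mathcal L_S\zeta)-\dF V(g_\zeta)|\leq\Gamma X\|\zeta\|_2$ for $\zeta\in\Test(\Omega,S')$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit the arguments $z(x)$ of $\chi$ and $p(x)$ of $\zeta$. For $\zeta\in\Test(\Omega,\R^n)$,
\[
 \trace(p_\tau Dg_\zeta)=\chi\trace(p_\tau\,D\zeta\,p)+D\chi(qp_\tau\zeta).
\]
The last term has modulus at most $\Gamma e|z||\zeta|$, because $D\chi$ vanishes on $\B_{1/2}$. Therefore, \ref{lem:expansion} shows that on $C$
\begin{align}
 \trace(p_\tau Dg_\zeta)&=\chi\Div\zeta+O(e^2+|z|^2)\|\zeta\|_1&&\text{if $\im\zeta\subset S$},\label{eq:tangential}\\
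 \trace(p_\tau Dg_\zeta)&=\chi\,Q_S(A_\tau,D\zeta)+O(e^2+|z|^2)\|\zeta\|_1&&\text{if $\im\zeta\subset S'$}.\label{eq:normal}
\end{align}
Integration of \eqref{eq:tangential} proves \eqref{it:proj1}.

Now let $\zeta\in\Test(\Omega,S')$, and choose an orthonormal basis $w_1,\dots,w_{n-m}$ of $S'$. Define $\zeta_j\in\Test(\Omega,S)$ by
\[
 Q_S(A,D\zeta)=\textstyle\sum_jw_j\bullet A(\zeta_j)\quad\text{for $A\in\Hom(S,S')$}.
\]
Then $\mathcal L_S\zeta=-\sum_j(\Div\zeta_j)w_j$. For $g=\sum_j(w_j\bullet z)g_{\zeta_j}$, the product rule and \eqref{eq:tangential} give
\[
 \trace(p_\tau Dg)=-\chi\,z\bullet\mathcal L_S\zeta+\chi\,Q_S(A_\tau,D\zeta)+O(e^2+|z|^2)\|\zeta\|_2.
\]
We subtract this from \eqref{eq:normal} and integrate with respect to $\nu$. Since $|g|\leq\Gamma|z|\|\zeta\|_1$, we have $|\dF V(g)|\leq\Gamma X\|\zeta\|_1$, and \eqref{it:proj2} follows.
\end{proof}

\section{Splitting off a sheet}\label{sec:sheet}

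\begin{definition}\label{def:sheet}
Suppose $V$ satisfies the density hypothesis, $M$ is an $m$ dimensional submanifold of class $1$, and $a\in U\cap M$. We call $a$ a \emph{sheet point of $V$ with sheet $M$} if $\theta(a)\geq1$, $\tau(a)=\Tan(M,a)$, $\h(V,a)$ is defined, and the three quantities
\[
 \mu(\B(a,r)\without M),\quad\textstyle\int_{M\cap\B(a,r)}|\theta-\theta(a)|\ud\Hm,\quad\|\dF V+\h(V,a)\mu\|\,\B(a,r)
\]
are $o(r^m)$ as $r\to0+$.
\end{definition}

\begin{remark}\label{rem:scaling}
For each $M$, $\mu$ almost all points of $M$ are sheet points with sheet $M$, by \cite[2.9.5--2.9.10, 2.10.19(4)]{Fed69}. Countably many $M$ cover $\mu$ almost all of $U$.

At a sheet point $a$, let $V_r$ and $M_r$ be the images of $V$ and $M$ under $x\mapsto(x-a)/r$, and let $\mu_r$, $\nu_r$ be the measures associated with $V_r$. Then $V_r$ satisfies the density hypothesis, $\mu_r\to\theta(a)\Hm\restrict\tau(a)$ weakly, and
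\begin{equation}\label{eq:scaled}
 \|\dF V_r+r\,\h(V,a)\mu_r\|(\B_5)=o(r).
\end{equation}
For the rest of the paper, $\Gamma$ may also depend on the varifolds and on $a$, and $r$ is assumed to be small. The objects of \ref{def:setting} are always formed with $V_r$ in place of $V$.
\end{remark}

\begin{lemma}\label{lem:sheet}
Suppose $a$ is a sheet point of $V$ with sheet $M$, and $S$ and $b$ depend on $r$ in such a way that $S\to\tau(a)$ and $b\to0$ as $r\to0+$. Then, $M_r\cap C$ is parametrized by
\[
 x_r(y)=y+b+\varphi_r(y)\quad\text{for $y\in\Omega$},
\]
where $\varphi_r\colon\Omega\to S'$ and $\|\varphi_r\|_1\to0$. The functions $\theta_r(y)=\theta(a+rx_r(y))$ satisfy $\int_\Omega|\theta_r-\theta(a)|\ud\Hm\to0$, and the following statements hold.
\begin{enumerate}
\item\label{it:sheet1} If $G_r\subset\Omega$ are Borel sets with $\Hm(\Omega\without G_r)\to0$, then $\mu_r(C\without x_r[G_r])\to0$.
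\item\label{it:sheet2} The total variation of $p_\#(\chi(z)\mu_r\restrict C)-\theta(a)\Hm\restrict\Omega$ tends to $0$.
\item\label{it:sheet3} Outside a subset of $\Omega$ whose measure tends to $0$, the derivatives of $\Phi$ and $\Psi$ equal $\theta_rf_S(D\varphi_r)$ and $\theta_rf_S(D\varphi_r)\varphi_r$, respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
The parametrization exists because $M$ is of class $1$. The assertion on $\theta_r$ and statements \eqref{it:sheet1} and \eqref{it:sheet2} follow from \ref{def:sheet} and the area formula.

To prove \eqref{it:sheet3}, let $E$ be the set of $x\in C\without M_r$ with $\theta(a+rx)\geq1$. It carries the remainder $\mu_r\restrict(C\without M_r)$, and
\[
 \Hm(p[E])\leq\Gamma\Hm(E)\leq\Gamma\mu_r(C\without M_r)\to0.
\]
Choose a Borel set containing $p[E]$ with the same $\Hm$ measure. Over its complement in $\Omega$, the measure $\nu_r\restrict C$ is carried by $M_r$, where $\chi(z)=1$ and $z=\varphi_r\circ p$. The area formula now gives both derivatives.
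\end{proof}

\begin{theorem}\label{thm:decay}
Suppose $a$ is a sheet point of $V$, $S=\tau(a)$, and $b=0$. Then,
\[
 \textstyle\int_{\B_4}(e^2+|z|^2)\ud\mu_r=o(r)\quad\text{and}\quad X=o(r)\quad\text{as $r\to0+$}.
\]
\end{theorem}

\begin{proof}
Let $H(r)$ be the minimum of $\int_{\B_5}\dist(x,P)^2\ud\mu_r\,x$ over all affine $m$ planes $P$, and let $P_r$ attain it. The weak convergence of $\mu_r$ implies $H(r)\to0$ and $P_r\to\tau(a)$. By scaling, $H(\lambda r)\leq\lambda^{-m-2}H(r)$ for $0<\lambda<1$.

We first prove the following assertion. \emph{There exists $0<\lambda<1$ such that, for every $1\leq K<\infty$, all sufficiently small $r$ with $H(r)\geq r/K$ satisfy $H(\lambda r)\leq\frac\lambda2H(r)$.}

Fix $K$, consider only radii with $H=H(r)\geq r/K$, and let $\lambda$ be small. In this part of the proof, $\Gamma$ is independent of $K$ and $\lambda$, whereas the terms $o(\cdot)$ may depend on them. Also, $S$ and $b$ are temporarily defined by $P_r=S+b$ with $b\in S'$. From \eqref{eq:scaled} we get $\|\dF V_r\|(\B_5)\leq\Gamma r\leq\Gamma KH$. Hence \ref{lem:caccioppoli} gives
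\begin{equation}\label{eq:small}
 \textstyle\int_{\B_4}(e^2+|z|^2)\ud\mu_r+\|\dF V_r\|(\B_5)+X\leq\Gamma KH.
\end{equation}
By \ref{lem:projection}\eqref{it:proj2}, we may apply \ref{lem:weyl} to $\Psi$ with $c=0$ and $\varepsilon=\Gamma KH$. The total variation of $\Psi$ is at most $\Gamma H^{1/2}$. Thus, for small $r$, we obtain a function $u$ with
\[
 \|u|\Omega_{1/2}\|_2\leq\Gamma H^{1/2}
\]
which differs from the derivative of $\Psi$ by at most $H^{3/4}$ outside a set of measure $\Gamma KH^{1/4}$.

Let $v=u/(\theta(a)F(S))$. Since $\theta_rf_S(D\varphi_r)/(\theta(a)F(S))\to1$ in measure, \ref{lem:sheet}\eqref{it:sheet3} provides Borel sets $G_r\subset\Omega$ with $\Hm(\Omega\without G_r)\to0$ and
\[
 |\varphi_r-v|=o(H^{1/2})\quad\text{uniformly on $G_r\cap\Omega_{1/2}$}.
\]
Let $\ell$ be the Taylor polynomial of $v$ of degree $1$ at $0$. Then
\[
 |\ell(y)|\leq\Gamma H^{1/2}\quad\text{and}\quad|v(y)-\ell(y)|\leq\Gamma H^{1/2}|y|^2\quad\text{for $y\in\Omega_{1/2}$}.
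\]
As $\lambda$ is small, $\B_{5\lambda}\subset C$ and $p[\B_{5\lambda}]\subset\Omega_{1/2}$. The set $Z=\B_{5\lambda}\without x_r[G_r]$ satisfies $\mu_r(Z)\to0$ by \ref{lem:sheet}\eqref{it:sheet1}. Therefore, \ref{lem:apriori} and \eqref{eq:small} yield
\[
 \textstyle\int_Z|z-\ell\circ p|^2\ud\mu_r=o(H).
\]
On $\B_{5\lambda}\without Z$ we have $z=\varphi_r\circ p$, and $\mu_r(\B_{5\lambda})\leq\Gamma\lambda^m$. Consequently,
\[
 \textstyle\int_{\B_{5\lambda}}|z-\ell\circ p|^2\ud\mu_r\leq\Gamma\lambda^{m+4}H+o(H).
\]
The function $|z-\ell\circ p|$ dominates the distance to its zero set, which is an affine $m$ plane. Hence $H(\lambda r)\leq(\Gamma\lambda^2+o(1))H(r)$, and the assertion follows on choosing $\lambda$ with $\Gamma\lambda\leq1/4$.

For each $K$ and all small $r$, we now have
\[
 \frac{H(\lambda r)}{\lambda r}\leq\max\Big\{\frac{H(r)}{2r},\frac{\lambda^{-m-3}}K\Big\}.
\]
Since $H$ is bounded near $0$, iteration gives $\limsup_{r\to0+}H(r)/r\leq\lambda^{-m-3}/K$. Thus $H(r)=o(r)$.

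From now on, $S=\tau(a)$ and $b=0$. Write $P_r$ as the graph of an affine map $y\mapsto\beta_r+\sigma_r(y)$ from $S$ to $S^\perp$; then $\beta_r\to0$ and $\sigma_r\to0$. By the weak convergence of $\mu_r$, all affine maps $y \mapsto \beta+\sigma(y)$ of this kind satisfy
\[
 |\beta|^2+|\sigma|^2\leq\Gamma\textstyle\int_{\B_1}|\beta+\sigma(S_\natural x)|^2\ud\mu_r\,x
\]
for small $r$. Applying this to the difference of the maps describing $P_r$ and $\frac12P_{r/2}$, we find
\[
 |\beta_r-\tfrac12\beta_{r/2}|+|\sigma_r-\sigma_{r/2}|\leq\Gamma(H(r)+H(r/2))^{1/2}=o(r^{1/2}).
\]
Summation over the radii $2^{-j}r$ gives $|\beta_r|+|\sigma_r|=o(r^{1/2})$. Hence $\int_{\B_5}|z|^2\ud\mu_r=o(r)$, and \eqref{eq:scaled} implies
\[
 \textstyle\int_{\B_5}|z|\ud\|\dF V_r\|\leq r|\h(V,a)|\int_{\B_5}|z|\ud\mu_r+o(r)=o(r).
\]
The conclusion now follows from \ref{lem:caccioppoli}.
\end{proof}

\section{Perpendicularity and locality}\label{sec:main}

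In this section, $S=\tau(a)$ and $b=0$. By \eqref{eq:scaled} and \ref{lem:sheet}\eqref{it:sheet2}, at a sheet point $a$ we have
\begin{equation}\label{eq:constant}
 \dF V_r(g_\zeta)=-r\theta(a)\textstyle\int\h(V,a)\bullet\zeta\ud\Hm+o(r)\|\zeta\|_0
\end{equation}
uniformly in $\zeta\in\Test(\Omega,\R^n)$.

\begin{theorem}\label{thm:density}
Suppose $V$ satisfies the density hypothesis and $a$ is a sheet point of $V$. Then, $\theta$ is $(\|V\|,m)$ approximately differentiable at $a$, and its approximate gradient $\nabla\theta(a)\in S$ satisfies
\[
 S_\natural(\h(V,a))=F(S)\nabla\theta(a)/\theta(a).
\]
Moreover, the vector $\n(V,a)=\h(V,a)-B(S)(\nabla\theta(a)/\theta(a))$ equals $q_S^*(\h(V,a))$ and is perpendicular to $S$.
\end{theorem}

\begin{proof}
Let $\xi=\theta(a)S_\natural(\h(V,a))$, and let $R$ be the measure $\Phi-r(\xi\bullet y)\Hm\restrict\Omega$, where $y$ is the variable in $S$. By \ref{lem:projection}\eqref{it:proj1}, \ref{thm:decay}, and \eqref{eq:constant},
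\begin{equation}\label{eq:gradient}
 |R(\Div\zeta)|\leq o(r)\|\zeta\|_1\quad\text{for $\zeta\in\Test(\Omega,S)$}.
\end{equation}
Taking $\zeta$ to be a gradient, we may apply \ref{lem:weyl} to the Laplace operator with $c=0$ and $\varepsilon=o(r)$. This gives harmonic functions $u_r$ such that $[R-u_r]_1=o(r)$ and the derivative of $R$ equals $u_r+o(r)$ in measure.

Fix a radial $\eta\in\Test(\Omega_{1/4},\R)$ with integral $1$. For $y\in\Omega_{1/2}$, the mean value property gives $Du_r(y)=-\int u_rD\eta(\cdot-y)\ud\Hm$. This is $o(r)$ uniformly in $y$, by \eqref{eq:gradient} and $[R-u_r]_1=o(r)$. Hence the derivative of $\Phi$ equals
\[
 u_r(0)+r\,\xi\bullet y+o(r)\quad\text{in measure on $\Omega_{1/2}$}.
\]
On the other hand, \ref{lem:expansion}\eqref{it:exp3} and \ref{thm:decay} imply
\[
 \textstyle\int_\Omega\theta_r|f_S(D\varphi_r)-F(S)|\ud\Hm\leq\Gamma\int_Ce^2\ud\mu_r=o(r).
\]
With $c_r=u_r(0)/F(S)$, we therefore infer from \ref{lem:sheet}\eqref{it:sheet3} that
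\[
 \theta_r(y)=c_r+rF(S)^{-1}\xi\bullet y+o(r)\quad\text{in measure on $\Omega_{1/2}$}.
\]
Since $\theta_{r/2}(y)=\theta_r(y/2)$, it follows that $c_r-c_{r/2}=o(r)$. Also $c_r\to\theta(a)$, so summation over dyadic radii gives $c_r=\theta(a)+o(r)$. Using $\theta_r(y)=\theta_{2r}(y/2)$, we arrive at
\begin{equation}\label{eq:theta}
 \theta_r(y)=\theta(a)+rF(S)^{-1}\xi\bullet y+o(r)\quad\text{in measure on $\Omega$}.
\end{equation}
In view of \ref{lem:sheet}\eqref{it:sheet1} and $\|\varphi_r\|_1\to0$, this means that $\theta$ is approximately differentiable at $a$ with gradient $F(S)^{-1}\xi$.

Finally, $p^*=F(S)^{-1}B(S)$ vanishes on $S^\perp$. Thus
\[
 p^*(\h(V,a))=B(S)(\nabla\theta(a)/\theta(a)),
\]
and $\n(V,a)=q^*(\h(V,a))\in(\ker q)^\perp=S^\perp$.
\end{proof}

\begin{theorem}\label{thm:locality}
Suppose $V_1,V_2\in\mathbf{RV}_m(U)$ satisfy the density hypothesis. Then,
\[
 \n(V_1,a)=\n(V_2,a)
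\]
for $\Hm$ almost all $a$ with $\boldsymbol{\Theta}^m(\|V_1\|,a)>0$ and $\boldsymbol{\Theta}^m(\|V_2\|,a)>0$.
\end{theorem}

\begin{proof}
By \ref{rem:scaling}, we may assume that $a$ is a sheet point of both varifolds with the same sheet $M$. We mark the objects belonging to $V_j$ with a superscript $j$; the plane $S$ and the functions $\varphi_r$ are common to both. Define
\[
 R_r=\frac{\Psi^1}{\theta^1(a)}-\frac{\Psi^2}{\theta^2(a)},\quad
 c=(S')_\natural\big(\h(V_2,a)-\h(V_1,a)\big),\quad A(r)=\frac{[R_r]_1}r.
\]
By \ref{lem:projection}\eqref{it:proj2}, \ref{thm:decay}, and \eqref{eq:constant},
\begin{equation}\label{eq:difference}
 R_r(\mathcal L_S\zeta)=r\textstyle\int c\bullet\zeta\ud\Hm+o(r)\|\zeta\|_2\quad\text{for $\zeta\in\Test(\Omega,S')$}.
\end{equation}
We will show that $A(r)\to0$.

By \ref{lem:sheet}\eqref{it:sheet3}, outside a set whose measure tends to $0$, the derivative of $R_r$ equals
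\[
 \big(\theta^1_r/\theta^1(a)-\theta^2_r/\theta^2(a)\big)f_S(D\varphi_r)\,\varphi_r.
\]
This is $o(r)$ in measure, by \eqref{eq:theta} and $\|\varphi_r\|_1\to0$. Applying \ref{lem:weyl} to \eqref{eq:difference}, we thus obtain functions $u_r$ such that
\[
 [R_r-u_r]_1=o(r),\quad u_r=o(r)\text{ in measure},\quad\|u_r|\Omega_{1/2}\|_2\leq\Gamma r(1+A(r)).
\]
The second property means that $|u_r|=o(r)$ uniformly outside a set of measure $o(1)$. Every point of $\Omega_{1/2}$ lies within distance $o(1)$ of a point of $\Omega_{1/2}$ outside that set. The bound on $Du_r$ then gives $\sup_{\Omega_{1/2}}|u_r|\leq o(r)(1+A(r))$, and hence
\begin{equation}\label{eq:half}
 [R_r]_{1/2}\leq o(r)(1+A(r)).
\end{equation}

Next, we compare the radii $r$ and $r/2$. For $\zeta\in\Test(\Omega,S')$ and $j=1,2$,
\[
 \textstyle\int\chi(z)\,z\bullet\zeta(p(x))\ud\nu^j_{r/2}\,x=2^{m+1}\int\chi(2z)\,z\bullet\zeta(2p(x))\ud\nu^j_r\,x.
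\]
We have $|\chi(2z)-\chi(z)||z|\leq4|z|^2$, and the left hand side of this inequality vanishes if $|z|\geq1$. By \ref{thm:decay}, replacing $\chi(2z)$ by $\chi(z)$ therefore changes the integral by $o(r)\|\zeta\|_0$. This shows $[R_{r/2}]_1\leq\Gamma[R_r]_{1/2}+o(r)$. Together with \eqref{eq:half}, we get
\[
 A(r/2)\leq o(1)(1+A(r)).
\]
Since $A$ is bounded on $[r_0/2,r_0]$ for small $r_0$, it is bounded on $(0,r_0]$, and then $A(r)\to0$.

For each fixed $\zeta$, the left hand side of \eqref{eq:difference} is now $o(r)$, so $c=0$. Thus $\h(V_1,a)-\h(V_2,a)$ is perpendicular to $\im q$ and is annihilated by $q^*$. The conclusion follows from \ref{thm:density}.
\end{proof}

\begin{corollary}\label{cor:integral}
Suppose $V_1,V_2\in\mathbf{IV}_m(U)$ and $\|\dF V_1\|$, $\|\dF V_2\|$ are Radon measures. Then, $\h(V_1,a)$ is perpendicular to $\Tan^m(\|V_1\|,a)$ for $\|V_1\|$ almost all $a$, and $\h(V_1,a)=\h(V_2,a)$ for $\Hm$ almost all $a$ at which both varifolds have positive density.
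\end{corollary}

\begin{proof}
An approximate gradient of an integer-valued function is zero. Hence $\n=\h$ almost everywhere for both varifolds, and \ref{thm:density} and \ref{thm:locality} apply.
\end{proof}

\begin{remark}
Locally, we may take $V_2$ in \ref{thm:locality} to be the varifold of density $1$ on a submanifold $M$ of class $2$. Denoting its mean curvature by $\h(M,\cdot)$, we obtain for every $V$ satisfying the density hypothesis
\[
 \h(V,a)=\h(M,a)+B(\Tan(M,a))\big(\nabla\theta(a)/\theta(a)\big)\quad\text{for $\|V\|$ almost all $a\in M$}.
\]
\end{remark}

The following consequence extends \cite[3.7, 3.8]{Cho22}, which concern integral varifolds and $F=1$.

\begin{corollary}
Suppose $V$, $W$, and $V-W$ satisfy the density hypothesis, and either $V$ and $W$ are integral or $W=V\restrict E\times\G$ for some Borel set $E$. Then, the measure
\[
 \sigma=\dF W+\h(V,\cdot)\|W\|
\]
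is singular with respect to $\|V\|$. If $\|\dF V\|$ is absolutely continuous with respect to $\|V\|$, then $\|\dF V\|=\|\dF W\|+\|\dF(V-W)\|$ holds if and only if $\sigma=0$.
\end{corollary}

\begin{proof}
In both cases, the densities of $V$ and $W$ have the same logarithmic approximate gradient $\|W\|$ almost everywhere. By \ref{thm:locality}, $\sigma$ is singular with respect to $\|W\|$. Likewise, $\sigma'=\dF(V-W)+\h(V,\cdot)\|V-W\|$ is singular with respect to $\|V-W\|$. As $\sigma+\sigma'$ is singular with respect to $\|V\|$, the measure $\sigma$ is also singular with respect to $\|V-W\|$, and hence with respect to $\|V\|$.

Under the additional hypothesis, $\sigma'=-\sigma$, so that
\[
 \|\dF W\|+\|\dF(V-W)\|=\|\dF V\|+2\|\sigma\|.\qedhere
\]
\end{proof}

\begin{example}\label{ex:tree}
The lower bound on the density is needed, even for $F=1$, $m=1$, and $n=2$. Let $d=(1,1)$ and $t_j=2^{-j/2}$, and define
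\[
 a_{j,k}=\big((k+\tfrac12)2^{-j},0\big)+t_jd\quad\text{for integers $j\geq0$ and $0\leq k<2^j$}.
\]
Join $a_{j,k}$ by a segment to each of the points $a'=a_{j+1,2k}$ and $a'=a_{j+1,2k+1}$. Give this segment the density $|v|$, where
\[
 v=2^{-j-1}\frac{a'-a_{j,k}}{t_j-t_{j+1}}=2^{-j-1}\big({-d}\pm(\kappa_j,0)\big),\qquad\kappa_j=\frac{2^{-j-2}}{t_j-t_{j+1}}\leq2^{-j/2}.
\]
Let $V$ be the sum of these segments and of $I=[0,1]\times\{0\}$ with density $1$. The segments starting at level $j$ have total weight $O(t_j)$, so $V\in\mathbf{RV}_1(\R^2)$.

Each segment contributes $v\bullet(g(a')-g(a_{j,k}))$ to $\dF V(g)$. At a point $a_{j,k}$ with $j\geq1$, the three coefficients of $g(a_{j,k})$ add up to $\pm2^{-j}(\kappa_{j-1},0)$, and these vectors are absolutely summable over $j$ and $k$. If we stop at level $j$, the terms at the free ends converge to $-\int_Id\bullet g\ud\mathscr H^1$ as $j\to\infty$. Thus $\dF V$ is the sum of $-d\,\mathscr H^1\restrict I$ and a finite atomic measure. Almost everywhere on the straight segment $I$, the density equals $1$ and $\h(V,\cdot)=(1,1)$. So the conclusions of both \ref{thm:density} and \ref{thm:locality} fail.
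\end{example}

\begin{remark}
The plan of first proving decay of order $o(r)$ and then using tangential variations is Brakke's \cite[5.6--5.8]{Bra78}. That such decay also suffices for locality was shown, for integral varifolds and $F=1$, by Menne \cite{Men13}. Both authors approximate the varifold by multiple-valued Lipschitzian functions. Here that approximation is replaced by the measures $\Phi$ and $\Psi$, together with the two bounds \ref{lem:apriori} and \ref{lem:sheet}\eqref{it:sheet3} on the remainder. This is why neither integrality nor a monotonicity identity is needed.
\end{remark}

\begin{thebibliography}{DGPR26}

\bibitem[All72]{All72}
William K. Allard.
On the first variation of a varifold.
\emph{Ann. of Math. (2)}, 95:417--491, 1972.

\bibitem[All86]{All86}
William K. Allard.
An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled.
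\emph{Proc. Sympos. Pure Math.}, 44:1--28, 1986.

\bibitem[AM03]{AM03}
Luigi Ambrosio and Simon Masnou.
A direct variational approach to a problem arising in image reconstruction.
\emph{Interfaces Free Bound.}, 5:63--81, 2003.

\bibitem[Bra78]{Bra78}
Kenneth A. Brakke.
\emph{The motion of a surface by its mean curvature}.
Princeton University Press, 1978.

\bibitem[Cho22]{Cho22}
Hsin-Chuang Chou.
Integral decompositions of varifolds.
arXiv preprint, 2022.

\bibitem[DDG18]{DDG18}
Guido De Philippis, Antonio De Rosa, and Francesco Ghiraldin.
Rectifiability of varifolds with locally bounded first variation with respect to anisotropic surface energies.
\emph{Comm. Pure Appl. Math.}, 71:1123--1148, 2018.

\bibitem[DGPR26]{DGPR26}
Guido De Philippis, Luca Gennaioli, Alessandro Pigati, and Filip Rindler.
Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael--Simon inequality.
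arXiv:2609.34573, 2026.

\bibitem[DP26]{DP26}
Guido De Philippis and Alessandro Pigati.
Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds.
arXiv:2601.10647, 2026.

\bibitem[DR16]{DR16}
Guido De Philippis and Filip Rindler.
On the structure of $\mathscr A$-free measures and applications.
\emph{Ann. of Math. (2)}, 184:1017--1039, 2016.

\bibitem[DT22]{DT22}
Antonio De Rosa and Riccardo Tione.
Regularity for graphs with bounded anisotropic mean curvature.
\emph{Invent. Math.}, 230:463--507, 2022.

\bibitem[Fed69]{Fed69}
Herbert Federer.
\emph{Geometric measure theory}.
Springer, 1969.

\bibitem[FT26]{FT26}
Benjy Firester and Raphael Tsiamis.
The anisotropic Michael--Simon inequality.
arXiv:2608.31164, 2026.

\bibitem[KS26]{KS26}
S{\l}awomir Kolasi\'nski and Mario Santilli.
Perpendicularity and locality for codimension-one varifolds with bounded anisotropic mean curvature.
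arXiv:2603.21983, 2026.

\bibitem[LM09]{LM09}
Gian Paolo Leonardi and Simon Masnou.
Locality of the mean curvature of rectifiable varifolds.
\emph{Adv. Calc. Var.}, 2:17--42, 2009.

\bibitem[Men13]{Men13}
Ulrich Menne.
Second order rectifiability of integral varifolds of locally bounded first variation.
\emph{J. Geom. Anal.}, 23:709--763, 2013.

\bibitem[San21]{San21}
Mario Santilli.
Second order rectifiability of varifolds of bounded mean curvature.
\emph{Calc. Var. Partial Differential Equations}, 60, 2021. arXiv:1907.02792.

\bibitem[Sch04]{Sch04}
Reiner Sch\"atzle.
Quadratic tilt-excess decay and strong maximum principle for varifolds.
\emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 3:171--231, 2004.

\bibitem[Sch09]{Sch09}
Reiner Sch\"atzle.
Lower semicontinuity of the Willmore functional for currents.
\emph{J. Differential Geom.}, 81:437--456, 2009.

\bibitem[Ste70]{Ste70}
Elias M. Stein.
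\emph{Singular integrals and differentiability properties of functions}.
Princeton University Press, 1970.

\end{thebibliography}

\end{document}
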